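\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\PP}{\mathcal P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\z}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\res}{res}

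\begin{document}

\title{Capelli Identities and Howe Duality at the Critical Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Capelli identity and Howe duality to the affine Lie algebras
$\widehat{\so}_{2m+2}$ and $\widehat{\spp}_{2m}$, which act in one oscillator
representation, both at the critical level. The resulting correspondence is
Langlands functoriality for $SO_{2m+1}\subset SO_{2m+2}$. In particular, we
prove the relation between the two centres predicted by Gaiotto.
\end{abstract}

\maketitle

\section{Introduction}

The Capelli identity [C] writes generators of the centre of $\U(\mathfrak{gl}_N)$
as normally ordered differential operators on a space of matrices. Howe [H]
explained it by means of dual pairs. The two members of such a pair act in the
oscillator representation, their centres have the same image there, and their
irreducible modules are matched with each other. For the pair
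$$
\g=\so_N,\qquad \g'=\spp_M
$$
Molev and Nazarov [MN] found explicit central elements, their images as
differential operators, and the relations between the two centres. The relations
are simplest when $N=M+2$, since the two families of generators then have equal
images [MN, Corollary 4.6]. This reflects the fact that the theta correspondence
for such a pair realizes the inclusion of Langlands dual groups
\begin{equation}\label{dual}
SO_{M+1}\subset SO_{M+2}\,;
\end{equation}
see [R], and [L] for the geometric version.

The aim of this article is to establish the same picture for loop algebras.
Throughout, $N=2n\ge4$ and $M=2m\ge2$. The affine Lie algebras $\widehat\g$ and
$\widehat\g'$ act in the oscillator representation $\PP$ attached to the loops in
$\CC^N\ot\CC^M$ [FeF], also known as the $\beta\gamma$-system. The completed
enveloping algebra of an affine Lie algebra has a non-trivial centre only at the
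critical level. By the theorem of Feigin and Frenkel [FF] this centre is the
algebra of functions on opers for the Langlands dual group. The two actions in
$\PP$ are both critical exactly when $N=M+2$. In that case \eqref{dual} defines
an embedding of the spaces of opers, and hence a homomorphism
$\iota:\z(\g)\to\z(\g')$ between the centres of the vacuum modules. Section 2
collects the facts that we need about these centres.

In Section 3 we compute the images in $\PP$ of a family of generators $D_k$ of
$\z(\g)$, for all $N$ and $M$. Theorem 3.1 gives them in normally ordered form.

In Section 4 we take $N=M+2$. Let $\gamma$ and $\gamma'$ be the maps from the two
vacuum modules to $\PP$. Theorem 4.1 states that
\begin{equation}\label{main1}
\gamma(S)=\gamma'(\iota S)\qquad\text{for all }\ S\in\z(\g),
\end{equation}
and that these elements exhaust the joint commutant of $\widehat\g$ and
$\widehat\g'$ in $\PP$. The relation \eqref{main1} was predicted from gauge theory
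by Gaiotto [G, Section 4]. For $m=1$ it is an equality of quadratic elements; see
[GW, Section 9.2]. Beem and Nair [BN] met the same vertex algebra in twisted
class $\mathcal S$ theories and examined its Drinfeld--Sokolov reduction for $m=1,2$.

Section 5 contains our main result, Theorem 5.1. Let $\la$ be a partition with at
most $m$ parts, and let $\VV_\la$ and $\VV'_\la$ be the Weyl modules over
$\widehat\g$ and $\widehat\g'$ with this highest weight. We prove that
\begin{equation}\label{main2}
\Hom_{\widehat\g}(\VV_\la,\PP)\cong\VV'_\la,\qquad
\Hom_{\widehat\g'}(\VV'_\la,\PP)\cong\VV_\la/(\Pf),
\end{equation}
where $\Pf$ is the Pfaffian generator of $\z(\g)$. No other Weyl modules map to
$\PP$. After fixing a central character, \eqref{main2} becomes a bijection
between the irreducible spherical $\widehat\g'$-modules and the irreducible
spherical $\widehat\g$-modules killed by $\Pf$. On the opers which label these
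modules, the bijection is the embedding \eqref{dual}. We also show that $\PP$ is
filtered by the modules $\VV'_\la$, and find the multiplicities (Theorem 5.7).

In Section 6 we pass to a curve. Theorem 6.1 shows that the inverse square root
of the non-abelian theta function intertwines the quantum Hitchin Hamiltonians of
$SO_{2m+2}$ and $Sp_{2m}$.

The closest earlier results concern two copies of one Lie algebra. Analogues of
\eqref{main1} and \eqref{main2} for chiral differential operators on a group are
in [AG] and [FG2]. The joint commutant of two critical copies of
$\widehat{\mathfrak{sl}}_n$ in a $\beta\gamma$-system was studied in [CGL]. The
method of bounding a commutant by invariant functions on an arc space is taken
from [LSS] and [LS]. That bound is too weak for \eqref{main2}. We sharpen it by
showing that \eqref{main1} forces the symbols to intertwine the shift of argument
subalgebras of $\U(\g)$ and $\U(\g')$, and then apply the cyclicity theorem of
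Feigin, Frenkel and Rybnikov [FFR].

The identity \eqref{main1} holds in every module over the vertex algebra $\PP$.
Multiplicities are determined here only for spherical modules. It would be
interesting to find the ramified version of \eqref{main2}.

\section{The centre at the critical level}

Let $e_{\pm1},\dots,e_{\pm n}$ be a basis of $\CC^N$, with the symmetric form
$(e_i,e_j)=\delta_{i,-j}$. Let $e'_{\pm1},\dots,e'_{\pm m}$ be a basis of $\CC^M$,
with the alternating form
$\langle e'_a,e'_b\rangle=\delta_{a,-b}\operatorname{sgn}a$. In this section $\fa$
is either $\g$ or $\g'$. For $\so_4$ the cited results are applied to its two
simple factors. The Cartan subalgebra $\h\subset\fa$ has the basis
$F_i=E_{ii}-E_{-i,-i}$ with $i>0$. We order the indices as $1,2,\dots,-2,-1$ and
let $\n\subset\fa$ consist of the strictly upper triangular matrices. Objects
attached to $\g'$ carry a prime whenever both algebras are present.

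Write $X[r]=Xt^r$. A module over $\widehat\fa$ has level $\kappa$ if
$$
[X[r],Y[k]]=[X,Y][r+k]+r\,\delta_{r,-k}\,\kappa(X,Y).
$$
The level is \emph{critical} if $\kappa(X,Y)=-\frac12\tr(\ad X\ad Y)$. Put
$\fa_-=t^{-1}\fa[t^{-1}]$ and $\fa_+=t\,\fa[t]$. Let $V_\la$ be the irreducible
$\fa$-module with dominant integral highest weight $\la$, on which $\fa_+$ acts by
zero. The \emph{Weyl module} $\VV_\la=\U(\fa_-)\ot V_\la$ is induced from it at
the critical level. We give $X[-r]$ the \emph{energy} $r$.

The vacuum module $\VV_0=\U(\fa_-)$ is a vertex algebra. Its translation operator
is the derivation $T:X[-r]\mapsto rX[-r-1]$. The field $S(x)$ of an element
$S\in\VV_0$ is given by $1(x)=1$ and
\begin{equation}\label{field}
(X[-r]S)(x)=X^{(r)}_+(x)\,S(x)+S(x)\,X^{(r)}_-(x).
\end{equation}
Here $X^{(r)}_\pm(x)$ are obtained by applying $\partial_x^{r-1}/(r-1)!$ to the
sums of $X[k]\,x^{-k-1}$ over $k<0$ and over $k\ge0$ respectively.

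The centre $\z(\fa)$ consists of the $\fa[t]$-invariants in $\VV_0$. It is a
commutative $T$-stable subalgebra of $\U(\fa_-)$. The \emph{Harish-Chandra
homomorphism} $\omega:\z(\fa)\to\U(\h_-)$ is defined by
$$
S-\omega(S)\in t^{-1}\n[t^{-1}]\,\U(\fa_-).
$$
Put $u_i=F_i[-1]$. With the rule $\partial u=u\,\partial+T(u)$ consider the operators
\begin{align*}
L&=(\partial-u_1)\cdots(\partial-u_n)\,\partial^{-1}(\partial+u_n)\cdots(\partial+u_1)
 =\textstyle\sum_k w_k\,\partial^{N-1-k},\\
L'&=(\partial-u_1)\cdots(\partial-u_m)\,\partial\,(\partial+u_m)\cdots(\partial+u_1)
 =\textstyle\sum_k w'_k\,\partial^{M+1-k},
\end{align*}
and the element $f=(T-u_1)\cdots(T-u_n)\,1$. The next theorem is due to Feigin and
Frenkel [FF]; see [F], and [M2] for this explicit form.

\begin{theorem}
The algebra $\z(\fa)$ is freely generated by elements $T^rS_k$ with $r\ge0$. Here
$S_k$ has energy $\deg P_k$ and its Poincar\'e--Birkhoff--Witt symbol is
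$P_k(X[-1])$, where the $P_k$ are any basic invariant polynomials of $\fa$. The
map $\omega$ is an injective homomorphism of differential algebras. Its image
contains all coefficients of $L$, respectively $L'$. As a differential algebra the
image is freely generated by $w_2,w_4,\dots,w_{N-2},f$ for $\fa=\g$, and by
$w'_2,w'_4,\dots,w'_M$ for $\fa=\g'$.
\end{theorem}

Denote by $\mathbf L,\mathbf L',\Pf$ the preimages of $L,L',f$ under $\omega$. The
coefficients of the series $S_k(x)$ are free topological generators of the centre
$Z$ of the completed enveloping algebra of $\widehat\fa$. It is the algebra of
functions on opers on the punctured disc for the dual Lie algebra, which is
$\so_N$ for $\g$ and $\so_{M+1}$ for $\g'$. In these terms $\omega$ is the Miura
transformation.

A smooth module of critical level is called \emph{spherical} if the action of
$\fa[[t]]$ integrates to the corresponding group. We write
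$(q)_\infty=\prod_{r\ge1}(1-q^r)$. The following is due to Frenkel and Gaitsgory.
Part (i) is proved in [FG1], and part (ii) is contained in the Main Theorem of [FG2].

\begin{theorem}
{\rm(i)} The map $Z\to\End\VV_\la$ is onto. Its image $Z_\la$ is the algebra of
functions on the opers with regular singularity, residue $-\la-\rho$ and trivial
monodromy. It is a polynomial algebra, graded by energy, with
$$
\ch Z_\la=(q)_\infty^{-\dim\h}\prod_{\alpha>0}
\bigl(1-q^{\langle\la+\rho,\alpha^\vee\rangle}\bigr).
$$
The module $\VV_\la$ is free over $Z_\la$.

{\rm(ii)} Every spherical module $\mathbb M$ on which $Z$ acts through $Z_\la$ is
isomorphic to $\VV_\la\ot_{Z_\la}\Hom(\VV_\la,\mathbb M)$. The irreducible
spherical modules are the modules $\VV(\chi)=\VV_\la\ot_{Z_\la}\CC_\chi$, where
$\la$ is dominant integral and $\chi$ is a character of $Z_\la$.
\end{theorem}

Suppose that $n=m+1$. The substitution $u_n=0$ takes $L$ to $L'$ and $f$ to zero.
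So it defines a surjective homomorphism
\begin{equation}\label{iota}
\iota:\z(\g)\to\z(\g'),\qquad \mathbf L\mapsto\mathbf L',\quad\Pf\mapsto0,
\end{equation}
and likewise $Z\to Z'$. The kernel of the latter is the closed ideal $(\Pf)$
generated by the coefficients of $\Pf(x)$. The equation $u_n=0$ cuts out the
Cartan subalgebra of $\so_{M+1}$ in that of $\so_{M+2}$. Hence $\iota$ is
restriction of functions along the embedding of opers given by \eqref{dual}. We
regard a partition $\la$ with at most $m$ parts as a dominant weight of both $\g$
and $\g'$. The next fact is known; cf.\ [BN], [Z].

\begin{proposition}
The map $\iota$ induces an isomorphism $Z_\la/(\Pf)\to Z'_\la$.
\end{proposition}

\begin{proof}
The diagram automorphism of $\g$ changes the sign of $u_n$. It fixes $\mathbf L$,
because $(\partial-u)\partial^{-1}(\partial+u)=\partial-u\,\partial^{-1}u$, and it
changes the sign of $\Pf$. It fixes $\la$, so it acts on $Z_\la$, and $(\Pf)$ is
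generated there by the anti-invariant elements. The homogeneous free generators of
$Z_\la$ can be chosen invariant or anti-invariant. So $Z_\la/(\Pf)$ is a
polynomial algebra.

Thus $Z_\la/(\Pf)$ and $Z'_\la$ are reduced quotients of $Z'$ of countable
dimension, and it suffices to compare their complex points. These are the same,
since $\rho=(\rho',0)$ and $SO_{M+1}$ embeds in the adjoint group of $\so_{M+2}$.
\end{proof}

For $\mu\in\fa^*$ consider the anti-homomorphism $\U(\fa_-)\to\U(\fa)[x^{-1}]$
\begin{equation}\label{psi}
\psi_\mu:\ X[-r]\mapsto\delta_{r1}\,\mu(X)+(-1)^{r-1}x^{-r}X .
\end{equation}
For $S\in\z(\fa)$ let $A_j(S,\mu)$ be the coefficient of $x^{-j}$ in
$\psi_\mu(S)$. These elements generate the \emph{shift of argument subalgebra}
$\mathcal A_\mu\subset\U(\fa)$. By [Ry], $\z(\fa)$ is the centralizer in
$\U(\fa_-)$ of the quadratic Sugawara element, so it is stable under the antipode.
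Since $\mathcal A_\mu=\mathcal A_{-\mu}$, our definition agrees with the usual one
by a homomorphism, and $\mathcal A_\mu$ is stable under the antipode of $\U(\fa)$.

Call $\mu$ \emph{principal} if it is non-zero on each simple root vector, and zero
on $\h$ and on all other root vectors. The next result is [FFR, Theorem B].

\begin{theorem}
If $\mu$ is principal, then the highest vector generates $V_\la$ as an
$\mathcal A_\mu$-module.
\end{theorem}

\section{Capelli identity for the affine Lie algebra $\widehat{\so}_N$}

In this section $n$ and $m$ are independent. The space $W=\CC^N\ot\CC^M$ carries
the product symplectic form $\langle\ ,\,\rangle$. Take the Weyl algebra with
generators $v[r]$, linear in $v\in W$, and relations
$$
[v[r],w[k]]=\delta_{r+k,-1}\,\langle v,w\rangle,\qquad r,k\in\mathbb Z.
$$
It acts in the ring $\PP$ of polynomials in the $v[r]$ with $r<0$, the other
generators acting by differentiations. The variable $v[r]$ has \emph{degree} $1$
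and energy $-r-\frac12$. For $X\in\spp(W)$ let $X[r]$ be the normally ordered
quadratic operator such that
$$
[X[r],v[k]]=(Xv)[r+k].
$$
These operators define a representation of level $-\frac12\tr_W(XY)$; see [FeF].
For $r<0$ the operator $X[r]$ is a degree preserving derivation plus
multiplication by a quadratic polynomial. For $r\ge0$ it is a degree preserving
derivation plus an operator of degree $-2$. We get maps
$$
\gamma:\U(\g_-)\to\PP,\qquad\gamma':\U(\g'_-)\to\PP,\qquad S\mapsto S\cdot1.
$$

Define $D_k\in\z(\g)$ and their generating function by
$$
\mathbf L^{-1}=\sum_{k\ge0}\partial^{1-N-k}D_k,\qquad
D(s)=\sum_{k\ge0}\frac{(N-2)!}{(N-2+k)!}\,D_k\,s^k .
$$
By Theorem 2.1 the elements $D_2,D_4,\dots,D_{N-2},\Pf$ generate the differential
algebra $\z(\g)$. Put $v(s)=\sum_{r\ge0}v[-1-r]\,s^r$. Let $e^a$ be the basis of
$\CC^M$ with $\langle e^a,e'_b\rangle=\delta_{ab}$. Define an $N\times N$ matrix
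$\Phi(s)$ over the commutative ring $\PP[[s]]$ by
$$
(\Phi(s)\,e_i,e_j)=\sum_a\,(e_i\ot e'_a)(s)\cdot(e_j\ot e^a)(0).
$$
Let $\Pi_l$ be the $O_N$-invariant projector of $(\CC^N)^{\ot l}$ onto the
traceless symmetric tensors.

\begin{theorem}
We have the equality in $\PP[[s]]$
$$
\gamma(D(s))=\sum_{l\ge0}\frac{s^l}{l!}\cdot
\frac{\tr\bigl(\Pi_l\,\Phi(s)^{\ot l}\bigr)}{\tr\Pi_l}\,.
$$
\end{theorem}

We first write $D(s)$ as an integral. The conjugation $\bar e_i=e_{-i}$ defines a
compact form of $O_N$ and a Hermitian form in which the $e_i$ are orthonormal. The
orbit of $F_1$ under this compact group consists of the matrices
$\xi=\zeta\zeta^*-\bar\zeta\bar\zeta^*$, where $\zeta$ is an isotropic unit
vector. Let $d\xi$ be the invariant probability measure on the orbit. Put
$$
g_\xi=\exp\sum_{r\ge1}\xi[-r]\,\frac{s^r}r\in\U(\g_-)[[s]].
$$
In the vector representation $g_\xi$ becomes $(1-s/t)^{-\xi}$.

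\begin{proposition}
We have $D(s)=\int g_\xi\,d\xi$.
\end{proposition}

This is a generating function for symmetrized Segal--Sugawara vectors of the kind
found in [Y]; see also [M1], [MM]. We give a direct proof in two lemmas. The
integral is a formal counterpart of the Hecke operators of [EFK].

\begin{lemma}
The coefficients of $\int g_\xi\,d\xi$ belong to $\z(\g)$.
\end{lemma}

\begin{proof}
The integral is $\g$-invariant, so we only have to show that it is killed in
$\VV_0$ by every $Y[1]$. The eigenvalues of $\ad\xi$ are $j=0,\pm1$. Up to central
terms, conjugation by $g_\xi^{-1}$ multiplies the $j$-th eigenspace by
$(1-s/t)^j$. Let $P=\frac12((\ad\xi)^2-\ad\xi)$ be the projector onto the
eigenspace with $j=-1$. Since $t\,(1-s/t)^{-1}=t+s\,(1-s/t)^{-1}$, we get in $\VV_0$
$$
Y[1]\,g_\xi=s\,\bigl((PY)[0]+\kappa(Y,\xi)\bigr)\,g_\xi .
$$
Take a basis $Y_b$ of $\g$ and write $PY=\sum c_b(\xi)Y_b$. Let $\delta_b$ be the
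complex vector field $[Y_b,\xi]$ on the orbit. Then $Y_b[0]\,g_\xi=\delta_bg_\xi$
and $\delta_bP=[\ad Y_b,P]$. Hence
$$
\sum_b\delta_bc_b=-\tr\ad(PY)+\tr(P\ad Y)=-\tfrac12\tr(\ad\xi\ad Y)=\kappa(Y,\xi).
$$
We used that $\tr((\ad\xi)^2\ad Y)=0$, the operators $\ad X$ being skew-symmetric.
Integration by parts now gives $\int Y[1]\,g_\xi\,d\xi=0$.
\end{proof}

Take real numbers $y<x$ and consider the orthogonal matrix
$$
h(t)=\Bigl(\frac{t-x}{t-y}\Bigr)^{\xi}
=1-\frac{x-y}{t-y}\,\zeta\zeta^*+\frac{x-y}{t-x}\,\bar\zeta\bar\zeta^* .
$$
Let $\tilde h(t)\in SO_{N-2}$ be the middle block of its Gauss decomposition. Its
entries are $h_{ij}-h_{i1}h_{1j}/h_{11}$ with $i,j\ne\pm1$.

\begin{lemma}
For almost all $\xi$ we have
$$
h_{11}(t)=\frac{(t-\alpha)(t-\beta)}{(t-y)(t-x)},\qquad
\tilde h(t)=\Bigl(\frac{t-\beta}{t-\alpha}\Bigr)^{\tilde\xi},
$$
where $y<\alpha<\beta<x$ and $\tilde\xi$ lies in the corresponding orbit for
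$O_{N-2}$. The pair $(\alpha,\beta)$ has the density
$(N-2)(N-3)(\beta-\alpha)^{N-4}(x-y)^{2-N}$. Given this pair, $\tilde\xi$ is
uniformly distributed.
\end{lemma}

\begin{proof}
We may take $y=0$ and $x=1$. Put $p_\pm=|\zeta_{\pm1}|^2$. The zeros of $h_{11}$
satisfy $\alpha\beta=p_+$ and $(1-\alpha)(1-\beta)=p_-$. The pair
$(\zeta_1,\zeta_{-1})$ is a linear reparametrization of the $2\times2$ corner $B$
of a Haar distributed real orthogonal matrix, with $\tr B^tB=2(p_++p_-)$ and
$\det B=p_+-p_-$. Therefore
$$
\det(1-B^tB)=1-2(p_++p_-)+(p_+-p_-)^2=(\beta-\alpha)^2 .
$$
So the zeros are real, and they lie between $0$ and $1$. The corner $B$ has
density proportional to $\det(1-B^tB)^{(N-5)/2}$; see [E, Chapter 7]. Since
$dp_+dp_-=(\beta-\alpha)\,d\alpha\,d\beta$, we get the stated density.

The residues of $h$ have rank one, so its $2\times2$ minors have at most simple
poles. It follows that
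$$
\tilde h(t)=1+\frac{R_1}{t-\alpha}+\frac{R_2}{t-\beta}
$$
with Hermitian matrices $R_1,R_2$ of rank at most one. The sum $R_1+R_2$ is the
middle block of $-\xi$. For almost all $\xi$ it is a non-zero Hermitian element of
$\so_{N-2}$. So it has rank two, and its image is a plane stable under
conjugation. This plane contains the images of $R_1$ and $R_2$. Thus $\tilde h(t)$
is a rotation of the plane, with eigenvalues $r(t)^{\pm1}$. These are non-constant,
equal $1$ at infinity, and have no poles other than simple ones at $\alpha,\beta$.
Hence they are $((t-\beta)/(t-\alpha))^{\pm1}$. The last statement follows from
$O_{N-2}$-equivariance.
\end{proof}

\begin{proof}[Proof of Proposition 3.2]
By Lemma 3.3 it suffices to compare the images under $\omega$. Consider more
generally the element $\exp\sum_r\xi[-r](x^r-y^r)/r$, which becomes $h(t)^{-1}$ in
the vector representation. Write it as a product of an upper unitriangular, a
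diagonal and a lower unitriangular factor, and let $d_\xi$ be the diagonal factor.
Modulo $t^{-1}\n[t^{-1}]\U(\g_-)$ the zero weight component of the product is
$d_\xi$. Put
$$
\Omega(x,y)=\frac{(x-y)^{N-2}}{(N-2)!}\int d_\xi\,d\xi,\qquad
\varphi(x)=\sum_{r\ge1}F_1[-r]\,\frac{x^r}{r}.
$$
A factor $(t-y)/(t-x)$ in the first diagonal entry of $d_\xi$ corresponds to
$e^{\varphi(x)-\varphi(y)}$. This entry is $h_{11}^{-1}$. So Lemma 3.4 gives
$$
\Omega(x,y)=\iint_{y<\alpha<\beta<x}e^{\varphi(\beta)-\varphi(x)}\;
\tilde\Omega(\beta,\alpha)\;e^{\varphi(\alpha)-\varphi(y)}\,d\alpha\,d\beta,
$$
where $\tilde\Omega$ is the same function for $\so_{N-2}$.

Represent $\partial^{-k}w$ with $k\ge1$ by the Volterra operator with kernel
$(x-y)^{k-1}e^{yT}w/(k-1)!$. This representation is multiplicative. Since
$\varphi'(x)=e^{xT}u_1$, the kernel of $(\partial\pm u_1)^{-1}$ is
$e^{\mp(\varphi(x)-\varphi(y))}$. For $O_2$ the orbit is $\{\pm F_1\}$, and then
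$\Omega$ is the kernel of
$$
\tfrac12(\partial+u_1)^{-1}+\tfrac12(\partial-u_1)^{-1}
=(\partial+u_1)^{-1}\partial\,(\partial-u_1)^{-1}.
$$
By induction on $n$, the function $\Omega$ is the kernel of $L^{-1}$. It remains
to set $x=s$ and $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem 3.1]
Put $b_a=\zeta\ot e'_a$ and $c_a=\bar\zeta\ot e^a$. These vectors span the
eigenspaces of $\xi$ in $W$ with eigenvalues $1$ and $-1$. For $k\ge0$ we have
$c_a[k]=\partial/\partial b_a[-1-k]$ and $b_a[k]=-\partial/\partial c_a[-1-k]$.
Conjugating by $g_\xi$ the operators which kill $1\in\PP$, we see that
$g_\xi\cdot1$ is killed by
$$
c_a[k]-s\,c_a[k-1],\qquad\sum_{r\ge0}s^r\,b_a[k-r],\qquad v[k]
$$
for all $k\ge0$ and $v\in\ker\xi$. A series killed by these operators is
determined by its part of degree zero, since its lowest coefficient in $s$ must be
a constant. By direct differentiation,
$$
g_\xi\cdot1=\exp\Bigl(s\sum_ab_a(s)\,c_a(0)\Bigr)
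=\exp\bigl(s\,(\Phi(s)\zeta,\bar\zeta)\bigr).
$$
By Schur's lemma the average of $(\zeta\zeta^*)^{\ot l}$ is $\Pi_l/\tr\Pi_l$. Now
apply Proposition 3.2.
\end{proof}

\section{Correspondence of the centres}

The Killing forms of $\g$ and $\g'$ are $N-2$ and $M+2$ times the trace forms of
their vector representations. The form $\tr_W(XY)$ is $M$ and $N$ times these
trace forms. So both levels are critical exactly when $N=M+2$. From now on we
assume that $n=m+1$. Then $\gamma$ and $\gamma'$ are homomorphisms of vertex
algebras from the critical vacuum modules to $\PP$. Put $\fk=\g\oplus\g'$ and
$K=SO_N\times Sp_M$.

\begin{theorem}
The map $\gamma'$ is an isomorphism of $\z(\g')$ onto $\PP^{\,\fk[t]}$, and
$\gamma(S)=\gamma'(\iota S)$ for every $S\in\z(\g)$. Thus
$$
\gamma(\mathbf L)=\gamma'(\mathbf L'),\qquad\gamma(\Pf)=0 .
$$
\end{theorem}

In particular, Theorem 3.1 also gives the images of the coefficients of
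$\mathbf L'^{\,-1}$, which generate $\z(\g')$.

We regard $\PP$ as the ring of functions on the space $JW=W[[s]]$ of arcs, by
setting $v(s)=\langle v,p(s)\rangle$ for $p\in JW$. The degree preserving parts of
the operators from $\fk[t]$ are then the vector fields of the action of the group
$JK=K[[s]]$. The \emph{symbol} of an element of $\PP$ is its component of top
degree.

For $p\in W$ define $\mu(p)\in\g^*$ and $\mu'(p)\in\g'^*$ by evaluating at $p$ the
quadratic forms $X[-1]\cdot1$. Up to non-zero scalars, they are the contractions
of $p\ot p$ to $\Lambda^2\CC^N$ and $\operatorname{S}^2\CC^M$. Put
$$
p_0=\sum_{a=1}^me_{-a}\ot e'_a+\sum_{a=1}^{m-1}e_{a+1}\ot e'_{-a}
+(e_n+e_{-n})\ot e'_{-m}.
$$
Let $\Sigma\subset W$ be the affine space of the vectors
$p_0+\sum_{a=1}^mc_a\,e_a\ot e'_a$. It plays the role of the Kostant slice. Its
arc space $J\Sigma$ has coordinates $c_{ar}$, where $c_a(s)=\sum_rc_{ar}s^r$.

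\begin{proposition}
{\rm(i)} Both $\mu(p_0)$ and $\mu'(p_0)$ are principal.

{\rm(ii)} For $p\in\Sigma$ the characteristic polynomial of $\mu'(p)$ is
$y^{2m}+\sum_a\varepsilon_ac_a\,y^{2a-2}$, where the $\varepsilon_a$ are non-zero
constants.

{\rm(iii)} The set $JK\cdot J\Sigma$ is dense in $JW$.
\end{proposition}

\begin{proof}
Set $e'_0=0$. Up to non-zero scalars we have
$$
\mu(p_0)=\sum_{a<m}e_{-a}\wedge e_{a+1}+e_{-m}\wedge(e_n+e_{-n}),\qquad
\mu'(p)=(e'_{-m})^2+\sum_ae'_a\,(e'_{1-a}+c_ae'_a).
$$
This gives (i). The matrix $\mu'(p)$ has non-zero constant entries along the chain
$$
e'_1\to\dots\to e'_m\to e'_{-m}\to\dots\to e'_{-1},
$$
and entries proportional to $c_a$ on the arrows $e'_{-a}\to e'_a$. Any two cycles
in this graph meet, which gives (ii).

For a general $p\in W$ the matrix $\mu'(p)$ is invertible with distinct
eigenvalues. By (ii) we can move $p$ by $Sp_M$ so that $\mu'(p)=\mu'(p_1)$ for some
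$p_1\in\Sigma$. Then $p$ and $p_1$ are systems of $M$ vectors in $\CC^N$ with the
same non-degenerate Gram matrix. By Witt's theorem they are conjugate under $O_N$,
hence under $SO_N$ because $M<N$. So the map $K\times\Sigma\to W$ is dominant, and
therefore smooth on a non-empty open set. Every arc starting in the image of that
set can be lifted, which gives (iii).
\end{proof}

\begin{proposition}
The map $\gamma':\z(\g')\to\PP^{\,\fk[t]}$ is bijective.
\end{proposition}

\begin{proof}
The image lies in $\PP^{\,\fk[t]}$ because the two actions commute. In Theorem 2.1
take for the $P'_k$ the coefficients of the characteristic polynomial. The symbols
of the elements $\gamma'(T^rS'_k)$ are the functions $T^rP'_k(\mu')$. By
Proposition 4.2(ii) they restrict to non-zero multiples of the coordinates on
$J\Sigma$. So they are algebraically independent, and $\gamma'$ is injective on
$\z(\g')$.

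The symbol of any $w\in\PP^{\,\fk[t]}$ is $JK$-invariant. On $J\Sigma$ it agrees
with a polynomial in the $T^rP'_k(\mu')$, and by Proposition 4.2(iii) it equals
this polynomial. Subtracting an element of $\gamma'(\z(\g'))$ we lower the degree
of $w$, and conclude by induction.
\end{proof}

For $k=1,\dots,m$ put
$$
\Delta_k(z)=\det\bigl[(e_i\ot e'_a)(z)\bigr]_{i,a=1}^k .
$$
If $v,w$ are among the vectors $e_i\ot e'_a$ with $1\le i,a\le m$, then
$\langle Xv,w\rangle=0$ for all $X\in\fk$. So on polynomials in the corresponding
series $v(z)$, the operator $X[r]$ with $r\ge0$ acts as the derivation
\begin{equation}\label{der}
v(z)\mapsto z^r\,(Xv)(z).
\end{equation}
In particular, for a partition $\la$ with at most $m$ parts the polynomial
$$
v_\la=\prod_{k=1}^m\Delta_k(0)^{\la_k-\la_{k+1}}
$$
is killed by $\fk_+$ and generates the $\fk$-module $V_\la\ot V'_\la$. It is the
joint highest vector of classical Howe duality, used also in [MN, Section 4]. Its
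energy is $|\la|/2$.

\begin{lemma}
The vector $v_\la$ does not belong to $\fk_-\PP$.
\end{lemma}

\begin{proof}
A polynomial of weight $\la$ for $\g$, or of weight $\la$ for $\g'$, has energy at
least $|\la|/2$. The operators from $\g_-$ raise the energy and preserve the
$\g'$-weight. Those from $\g'_-$ raise the energy and preserve the $\g$-weight. So
any vector of weight $(\la,\la)$ in $\fk_-\PP$ has energy greater than $|\la|/2$.
\end{proof}

\begin{proof}[Proof of Theorem 4.1]
Let $S\in\z(\g)$. Then $\gamma(S)\in\PP^{\,\fk[t]}$. By Proposition 4.3 we have
$\gamma(S)=\gamma'(S')$ for some $S'\in\z(\g')$, and hence $S(x)=S'(x)$ on $\PP$.
We identify $S'$ by the calculation of eigenvalues familiar from the Gaudin model
[FFRe]. Take any product
$$
w=\Delta_{k_1}(z_1)\cdots\Delta_{k_l}(z_l)\in\PP[[z_1,\dots,z_l]].
$$
By \eqref{der} it is killed by $\n[t]$ and $\n'[t]$. For both $\g$ and $\g'$ it is
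an eigenvector of $\sum_{r\ge0}F_i[r]\,x^{-r-1}$ with the eigenvalue
$$
u_i(x)=\sum_{j:\ k_j\ge i}\frac1{x-z_j}\,.
$$
Here $u_n(x)=0$. By \eqref{field} and the definition of $\omega$ we get, modulo
$\fk_-\PP$,
$$
S(x)\,w\equiv\omega(S)\bigl(u_1(x),\dots,u_m(x),0\bigr)\,w,\qquad
S'(x)\,w\equiv\omega(S')\bigl(u_1(x),\dots,u_m(x)\bigr)\,w,
$$
where $T$ acts as $\partial_x$. The constant term of $w$ is one of the vectors
$v_\la$. By Lemma 4.4 the two scalar factors are equal.

Both factors are rational in $x,z_1,\dots,z_l$, so we may set $x=0$. The Taylor
coefficients of $u_i(x)-u_{i+1}(x)$ at $x=0$ are, up to sign, the power sums of
the $z_j^{-1}$ with $k_j=i$. By taking enough factors in $w$ we make any finite
set of these coefficients algebraically independent. Hence $\omega(S')$ is
obtained from $\omega(S)$ by setting $u_n=0$, that is $S'=\iota S$.
\end{proof}

\section{Howe duality at the critical level}

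For dominant integral weights $\nu$ of $\g$ and $\la$ of $\g'$ put
$$
H_{\nu\la}=\Hom_{\widehat\g\oplus\widehat\g'}(\VV_\nu\ot\VV'_\la,\PP)
=\Hom_{\fk[t]}(V_\nu\ot V'_\la,\PP).
$$
The centres $Z$ and $Z'$ act on this space through $Z_\nu$ and $Z'_\la$. By
Theorem 4.1 their actions are related by $\iota$. We write $H_\la=H_{\la\la}$, and
regard $v_\la$ as an element of $H_\la$.

\begin{theorem}
{\rm(i)} We have $H_{\nu\la}=0$ unless $\nu=\la$. The $Z'_\la$-module $H_\la$ is
free of rank one, with generator $v_\la$.

{\rm(ii)} For any partition $\la$ with at most $m$ parts we have
$$
\Hom_{\widehat\g}(\VV_\la,\PP)\cong\VV'_\la,\qquad
\Hom_{\widehat\g'}(\VV'_\la,\PP)\cong\VV_\la\ot_{Z_\la}Z'_\la=\VV_\la/(\Pf).
$$
If $\nu_n\ne0$ then $\Hom_{\widehat\g}(\VV_\nu,\PP)=0$.
\end{theorem}

Characters $\chi$ of $Z_\nu$ and $\chi'$ of $Z'_\la$ are opers without monodromy.
Define the theta lifts of the corresponding irreducible modules as the
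multiplicity spaces with fixed central character,
$$
\Theta(\chi)=\Hom_{\widehat\g}(\VV_\nu,\PP)\ot_{Z_\nu}\CC_\chi,\qquad
\Theta'(\chi')=\Hom_{\widehat\g'}(\VV'_\la,\PP)\ot_{Z'_\la}\CC_{\chi'}.
$$
Theorems 2.2 and 5.1, with Proposition 2.3, give the following.

\begin{corollary}
For every $\chi'$ the $\widehat\g$-module $\Theta'(\chi')$ is irreducible and
isomorphic to $\VV(\chi'\circ\iota)$. The $\widehat\g'$-module $\Theta(\chi)$ is
isomorphic to $\VV'(\chi')$ if $\chi=\chi'\circ\iota$, and is zero if $\chi$ is
not of this form.
\end{corollary}

The proof of Theorem 5.1 takes four propositions. Let $w\in H_{\nu\la}$, let
$\xi\in V_\nu$ and $\eta\in V'_\la$. Write $\sum S_{(1)}\ot S_{(2)}$ for the
coproduct of $S\in\U(\g_-)$. From \eqref{field} and \eqref{psi} we get by induction
\begin{equation}\label{cop}
S(x)\,w(\xi\ot\eta)=\sum\,(e^{xT}S_{(1)})\cdot w\bigl(\psi_0(S_{(2)})\,\xi\ot\eta\bigr).
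\end{equation}
The same holds for $\g'$. Denote by $S\{j\}$ the coefficient of $x^{-j}$ in $S(x)$.

\begin{proposition}
If $H_{\nu\la}\ne0$ then $\nu=\la$.
\end{proposition}

\begin{proof}
Let $S\in\z(\g)$ have energy $d$. Take highest vectors $\xi,\eta$ in \eqref{cop}.
We see that $S\{d\}$ acts on $H_{\nu\la}$ by the scalar $x^d\,\omega(S)$ evaluated
at $u_i=\nu_i/x$. For $S=\Pf$ this scalar is $\pm\prod_i(\nu_i+n-i)$. By Theorem
4.1 it vanishes, so $\nu_n=0$.

At $u_i=\la_i/x$ the operator $L'$ has the indicial roots $m$ and
$m\pm(\la_i+n-i)$ with $i=1,\dots,m$. By Theorem 4.1 we get the same operator at
$u_i=\nu_i/x$. Hence $\nu=\la$.
\end{proof}

This part of Theorem 4.1 is the matching of infinitesimal characters from [MN,
Corollary 4.6]. We now use the other coefficients of the fields.

Filter $H_\la$ by degree. An element $\sigma\in\gr H_\la$ is a $JK$-equivariant
polynomial map, which sends an arc $p\in JW$ to a bilinear form $\sigma_p$ on
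$V_\la\times V'_\la$. Here $JK$ acts on these two modules through $K$.

\begin{proposition}
For any $\sigma\in\gr H_\la$ and $S\in\z(\g)$ we have
\begin{equation}\label{inter}
\sigma_p\bigl(A_j(S,\mu(p(0)))\,\xi,\ \eta\bigr)
=\sigma_p\bigl(\xi,\ A_j(\iota S,\mu'(p(0)))\,\eta\bigr).
\end{equation}
If $H\subset H_\la$ is a $Z'$-submodule, then $\gr H$ is stable under the passage
from $\sigma$ to the right hand side of \eqref{inter}. It is also stable under
multiplication by the functions $T^rP'_k(\mu')$.
\end{proposition}

\begin{proof}
We may assume that $S$ has energy $d$ and that $\sigma$ is the symbol of an element
$w$ of degree $e$. An element of $\U(\g_-)$ of energy $c$ raises the degree in
$\PP$ by at most $2c$. Its part of degree $2c$ is multiplication by a function of
$p$, namely by the value of the character
$$
X[-r]\mapsto\delta_{r1}\,\mu(p(0))(X)
$$
on that element. This character vanishes on the image of $T$.

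In the coefficient of $x^{-j}$ in \eqref{cop} only elements of $\U(\g_-)$ of
energy $d-j$ occur. So $S\{j\}w$ has degree at most $e+2(d-j)$, and its component
of this degree is the left hand side of \eqref{inter}. In the same way the right
hand side is the component of the same degree of $(\iota S)\{j\}w$. These two
elements of $H_\la$ coincide by Theorem 4.1. This proves \eqref{inter} and the
first statement about $H$.

Finally, take $S'=T^rS'_k$. By \eqref{cop} the element $S'\{0\}w$ equals $S'\cdot w$
plus terms of lower degree. So its symbol is $T^rP'_k(\mu')\,\sigma$.
\end{proof}

Shift of argument operators depending on a point of a slice, as in \eqref{inter},
are also the subject of [Ha]. Let $\xi_\la$ be the highest vector of $V_\la$. Define
$$
\res:\gr H_\la\to(V'_\la)^*\ot\CC[J\Sigma],\qquad
(\res\sigma)(p)=\sigma_p(\xi_\la,\,\cdot\,).
$$

\begin{proposition}
The map $\res$ is injective.
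\end{proposition}

\begin{proof}
Suppose that $\res\sigma=0$, and take $p\in J\Sigma$. The kernel of $\sigma_p$ in
$V_\la$ contains $\xi_\la$. By \eqref{inter} it is stable under
$\mathcal A_{\mu(p(0))}$. By Theorem 2.4 and Proposition 4.2(i), the vector
$\xi_\la$ is cyclic for this algebra when $p(0)=p_0$. Cyclicity is an open
condition, so it holds for all $p(0)$ in a dense open subset of $\Sigma$. Hence
$\sigma$ vanishes on $J\Sigma$. By equivariance and Proposition 4.2(iii), $\sigma=0$.
\end{proof}

Let us compare the gradings. Call \emph{height} the eigenvalue of the half-sum of
the positive coroots of $\fk$. For $i,a>0$ the vectors $e_i$ and $e'_a$ have
heights $n-i$ and $n-a-\frac12$. So $p_0$ has height $-\frac12$, and
$e_a\ot e'_a$ has height $2(n-a)-\frac12$. Grade $\CC[J\Sigma]$ by giving $c_{ar}$
the grade $2(n-a)+r$. Then an element of $\PP$ of energy $c$ and height $j$
restricts on $J\Sigma$ to a polynomial of grade $c-j$. It is enough to check this
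for the variables $v[r]$.

Grade $(V'_\la)^*$ so that the functionals on the space of height $j$ have grade
$j$ plus the height of $\xi_\la$. Then $\res$ takes energy to grade. The lowest
grade in $(V'_\la)^*$ is
$$
\sum_i\la_i(n-i)-\sum_i\la_i(n-i-\tfrac12)=|\la|/2,
$$
and it is attained only on the highest vector of this module. By the principal
specialization of the Weyl character formula, the target of $\res$ has the character
\begin{equation}\label{chres}
q^{|\la|/2}\prod_{\alpha>0}
\frac{1-q^{\langle\la+\rho',\alpha^\vee\rangle}}{1-q^{\langle\rho',\alpha^\vee\rangle}}
\ \prod_{k=1}^m\prod_{r\ge2k}\frac1{1-q^r}=q^{|\la|/2}\,\ch Z'_\la .
\end{equation}
Here $\alpha$ runs through the positive roots of $\g'$. We used Theorem 2.2(i) and
the fact that the exponents of $\g'$ are $1,3,\dots,2m-1$.

\begin{proposition}
The restriction of $\res$ to $\gr(Z'v_\la)$ is surjective.
\end{proposition}

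\begin{proof}
By Propositions 4.2(ii) and 5.4 the image is a graded $\CC[J\Sigma]$-submodule. By
the graded Nakayama lemma it suffices to show that its values at the constant arc
$p_0$ fill $(V'_\la)^*$.

These values form a subspace stable under the transposes of the elements of
$\mathcal A_{\mu'(p_0)}$, by Proposition 5.4 and surjectivity of $\iota$. This
algebra is stable under the antipode, so the subspace is a submodule of
$(V'_\la)^*$ over it. By Proposition 5.5 the image of $v_\la$ is a non-zero element
of grade $|\la|/2$. So it is a constant function, whose value is the highest
vector of $(V'_\la)^*$. Now apply Theorem 2.4 and Proposition 4.2(i).
\end{proof}

\begin{proof}[Proof of Theorem 5.1]
By Propositions 5.5 and 5.6 we have $H_\la=Z'v_\la$, and the character of $H_\la$
is \eqref{chres}. So the surjection $Z'_\la\to H_\la$ is bijective. With
Proposition 5.3 this gives (i).

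The space $\Hom_{\widehat\g}(\VV_\la,\PP)$ is a spherical $\widehat\g'$-module. By
Theorem 4.1 the centre $Z'$ acts on it through $Z_\la/(\Pf)$, which is $Z'_\la$ by
Proposition 2.3. By Theorem 2.2(ii) this module is
$\VV'_\la\ot_{Z'_\la}H_\la\cong\VV'_\la$. Similarly, $Z$ acts on
$\Hom_{\widehat\g'}(\VV'_\la,\PP)$ through the quotient $Z'_\la$ of $Z_\la$. So
this module is $\VV_\la\ot_{Z_\la}H_\la$.

If $\nu_n\ne0$, then by (i) the spherical module $\Hom_{\widehat\g}(\VV_\nu,\PP)$
has no non-zero $\g'_+$-invariant vectors. Hence it is zero.
\end{proof}

Theorem 5.1 describes the maps from Weyl modules to $\PP$. The next theorem shows
that these multiplicities account for the whole of $\PP$. Characters are taken
with respect to the energy and the maximal torus of $K$.

\begin{theorem}
The module $\PP$ is free over $\U(\g'_-)$. It has an increasing filtration whose
quotients are direct sums of Weyl modules $\VV'_\la$. The multiplicity of
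$\VV'_\la$ has the character $q^{|\la|/2}\ch\bigl(\VV_\la/(\Pf)\bigr)$.
\end{theorem}

\begin{proof}
We first prove that
\begin{equation}\label{char}
\ch\PP=\sum_\la q^{|\la|/2}\,\ch\bigl(\VV_\la/(\Pf)\bigr)\,\ch\VV'_\la .
\end{equation}
This is a form of the denominator identity for the affine superalgebra of
$\mathfrak{osp}(2m+2|2m)$; cf.\ [GR]. Let $a_1,\dots,a_n,b_1,\dots,b_m$ be
coordinates on the torus. Put
$$
\theta(x)=\prod_{r\ge0}(1-q^rx)(1-q^{r+1}/x),\qquad
[a,b]=a\,\theta(b/a)\,\theta(1/ab).
$$
We have $\theta(qx)=\theta(1/x)=-\theta(x)/x$. Write $l_k=\la_k+n-k$ for
$k=1,\dots,m$. By the Weyl character formula
$$
\ch\VV_\la=\frac{\det[\,a_i^{l_k}+a_i^{-l_k}\mid1\,]}{(q)_\infty^n\prod_{i<j}[a_i,a_j]},
\qquad
\ch\VV'_\la=\frac{\det[\,b_j^{l_k}-b_j^{-l_k}\,]}
{(q)_\infty^m\prod_jb_j\theta(b_j^{-2})\prod_{i<j}[b_i,b_j]},
$$
where the last column of the first matrix consists of ones. By Theorem 2.2(i) the
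passage to $\VV_\la/(\Pf)$ multiplies the first character by
$$
\ch Z'_\la/\ch Z_\la=(q)_\infty\prod_k(1-q^{l_k})^{-1}.
$$
Let $G_m$ be the product of the two denominators above and of
$$
\ch\PP=\prod_{i,j}\theta(q^{1/2}a_ib_j)^{-1}\theta(q^{1/2}b_j/a_i)^{-1}.
$$
By the Cauchy--Binet formula, \eqref{char} is equivalent to
\begin{equation}\label{frob}
G_m=q^{-m(m+1)/4}\,(q)_\infty\det[\,Q(a_i,b_j)\mid1\,],
\end{equation}
where
$$
Q(a,b)=\sum_{l\ge1}\frac{q^{l/2}(a^l+a^{-l})(b^l-b^{-l})}{1-q^l}\,.
$$
For $|q|<1$ the function $Q$ extends meromorphically, with $Q(a,qb)=Q(a,b)+2$. Its
poles are simple and lie at $b\in q^{\mathbb Z+1/2}a^{\pm1}$. Near $q^{1/2}b=a$ it
is asymptotic to $(1-q^{1/2}b/a)^{-1}$.

Both sides of \eqref{frob} are invariant under $b_1\mapsto qb_1$, change sign
under $b_1\mapsto b_1^{-1}$, and have at most simple poles at these points with
$a=a_i$. Both are antisymmetric in the $a_i$ and invariant under
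$a_i\mapsto a_i^{-1}$. So it suffices to compare the residues at $q^{1/2}b_1=a_1$.
There the factors of $G_m$ which involve $a_1$ or $b_1$, together with
$(q)_\infty^2$, are asymptotic to
$$
\frac{b_1}{1-q^{1/2}b_1/a_1}\cdot a_1^{-m}\cdot b_1^{m-1}
\ \sim\ \frac{q^{-m/2}}{1-q^{1/2}b_1/a_1}\,.
$$
The three factors on the left come from the terms with $a_1,b_1$ only, with one of
$a_2,\dots,a_n$, and with one of $b_2,\dots,b_m$. The remaining factors form
$G_{m-1}$. Since $G_0=(q)_\infty$, we get \eqref{frob} by induction.

Now choose a $K$-equivariant, energy preserving projection $\pi$ of $\PP$ onto
$\PP^{\g'_+}$. The map $w\mapsto(u\mapsto\pi(uw))$ embeds $\PP$ in the graded space
$\Hom(\U(\g'_+),\PP^{\g'_+})$, because every non-zero $\g'_+$-submodule contains a
non-zero invariant. By Theorem 5.1(ii) the character of this space is the right
hand side of \eqref{char}. So the embedding is bijective, and the graded dual of
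$\PP$ is free over $\U(\g'_+)$.

The anti-automorphism $v[r]\mapsto\sqrt{-1}\,v[-1-r]$ of the Weyl algebra
identifies $\PP$ with its graded dual, and takes $X[r]$ to $-X[-r]$. Thus $\PP$ is
free over $\U(\g'_-)$, on a space of generators dual to $\PP^{\g'_+}$. The required
filtration consists of the $\widehat\g'$-submodules generated by the vectors of
bounded energy.
\end{proof}

\section{Theta function and quantum Hitchin Hamiltonians}

Let $\mathcal C$ be a smooth projective curve of genus at least two, and let
$\vartheta$ be a square root of its canonical bundle. For a $K$-bundle $\mathcal E$
let $W_{\mathcal E}$ be the associated vector bundle with fibre $W$. Then
$W_{\mathcal E}\ot\vartheta$ has Euler characteristic zero. So the line bundle
$\mathcal D=\det R\Gamma(\mathcal C,W_{\mathcal E}\ot\vartheta)^{-1}$ on
$$
\operatorname{Bun}_K=\operatorname{Bun}_{SO_{2m+2}}\times\operatorname{Bun}_{Sp_{2m}}
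$$
has a canonical section $\tau$, the \emph{non-abelian theta function}. It vanishes
exactly where $W_{\mathcal E}\ot\vartheta$ has a non-zero section. It is not
identically zero, as one sees by taking sums of general line bundles of degree
zero and their duals.

Recall the construction of Beilinson and Drinfeld [BD]. Fix a point
$o\in\mathcal C$ with a coordinate $t$. The Lie algebra $\fk((t))$ acts on the
space of $K$-bundles trivialized on the formal disc at $o$. This action lifts to
the pull-back of $\mathcal D$, with level $\tr_W(XY)$. Hence it lifts to the
locally defined bundle $\mathcal D^{-1/2}$ at the critical level. Local sections
of $\mathcal D^{-1/2}$ on $\operatorname{Bun}_K$ are the $\fk[[t]]$-invariant
sections of the pull-back. Elements $S\in\z(\g)$ and $S'\in\z(\g')$ lie in
$\U(\fk_-)$ and preserve the invariant sections. The resulting twisted
differential operators $\mathcal H_S$ and $\mathcal H'_{S'}$ are the \emph{quantum
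Hitchin Hamiltonians}. They act along the first and the second factor of
$\operatorname{Bun}_K$ respectively.

\begin{theorem}
On the open set where $\tau\ne0$ we have
$$
\mathcal H_S\,\tau^{-1/2}=\mathcal H'_{\iota S}\,\tau^{-1/2}
\qquad\text{for all }\ S\in\z(\g).
$$
In particular, $\tau^{-1/2}$ is killed by all the Pfaffian Hamiltonians.
\end{theorem}

\begin{proof}
We use the standard fact that $\tau^{-1/2}$ is the partition function of $\PP$,
cf.\ [GW, Section 9], and include its verification. Identify $v[r]$ with $vt^r$.
The commutator in the Weyl algebra is then the residue form on $W((t))$. Put
$W_-=t^{-1}W[t^{-1}]$. By the residue theorem the subspace
$$
\Lambda=\Gamma(\mathcal C\setminus o,\,W_{\mathcal E}\ot\vartheta)\subset W((t))
$$
is isotropic. Where $\tau\ne0$ it is the graph of a linear map $A:W_-\to W[[t]]$.
So there is a unique functional $\ell_\Lambda$ on $\PP$ which vanishes on
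$\Lambda\PP$ and has $\ell_\Lambda(1)=1$. For $w\in\PP$ put
$f_w(\Lambda)=\ell_\Lambda(w)$.

Let $X\in\fk_-$. It acts on functions by differentiation along
$e^{-\epsilon X}\Lambda$. To first order in $\epsilon$, the functional attached to
$e^{-\epsilon X}\Lambda$ is proportional to $\ell_\Lambda\circ e^{\epsilon X}$. Hence
$$
Xf_w=f_{Xw}-\ell_\Lambda(X\cdot1)\,f_w .
$$
Let $B:W[[t]]\to W_-$ be the finite rank map sending $\eta$ to the polar part of
$X\eta$. The section $\tau$ is the determinant of the projection $\Lambda\to W_-$.
So $X\tau=-\tr(AB)\,\tau$; see [SW, Section 3].

Take dual bases $\xi_i$ of $W_-$ and $\eta_i$ of $W[[t]]$, with
$[\eta_i,\xi_j]=\delta_{ij}$. Then $\eta_iX\cdot1=-B\eta_i$, and so
$X\cdot1=-\frac12\sum_i(B\eta_i)\,\xi_i$. Since
$\ell_\Lambda(\xi'\xi)=-[A\xi',\xi]$ for $\xi,\xi'\in W_-$, we get
$\ell_\Lambda(X\cdot1)=\frac12\tr(AB)$. Therefore
$$
X\bigl(\tau^{-1/2}f_w\bigr)=\tau^{-1/2}f_{Xw}.
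$$
It follows that $\mathcal H_S\,\tau^{-1/2}=\tau^{-1/2}f_{\gamma(S)}$ and
$\mathcal H'_{S'}\,\tau^{-1/2}=\tau^{-1/2}f_{\gamma'(S')}$. Now apply Theorem 4.1.
\end{proof}

\end{document}
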